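# The Oppenheim conjecture over function fields: density of values in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine exactly which nondegenerate isotropic quadratic forms in $n\ge3$ variables over a local field of positive characteristic take a dense set of values at integral points. In odd characteristic all irrational forms do, and every orbit of the ternary orthogonal group on the space of lattices is closed or dense. In characteristic 2 the Oppenheim conjecture on small values is true for $n\ge4$ and false for $n=3$. We find all the counterexamples.

## 1. Results

Let $K$ be a global function field of characteristic $p$, let $\nu$ be a place, and put $k=K_\nu$. Let $\mathcal O$ be the ring of functions regular away from $\nu$. The basic example is $\mathcal O=\mathbb F_p[T]$, $k=\mathbb F_p((1/T))$. A nonzero $x\in\mathcal O^n$ is *primitive* if $Kx\cap\mathcal O^n=\mathcal Ox$.

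A quadratic form $Q$ on $k^n$ has polar form $B(x,y)=Q(x+y)-Q(x)-Q(y)$. It is *nondegenerate* if its quadric is smooth. This means that $B$ has zero radical, or that $p=2$, $n$ is odd, and the radical is a line on which $Q$ does not vanish. A *$K$-form* is a form with coefficients in $K$. The form $Q$ is *irrational* if it is not a scalar multiple of a $K$-form.

### Previous results

Over $\mathbb R$, the Oppenheim conjecture was proved by Margulis [Ma]. Dani and Margulis [DM1] proved density at primitive vectors and the closed-or-dense theorem for ternary forms. Borel and Prasad [BP] treated number fields.

In positive characteristic, the best result I know for arbitrary forms is Mohammadi's [Mo]. If $p\ne2$, $n\ge3$, and $Q$ is nondegenerate, isotropic and irrational, then
$$\inf\{|Q(x)|:0\ne x\in\mathcal O^n\}=0.$$
The value $Q(x)=0$ is allowed here. He deduces this by showing that relatively compact orbits of the ternary orthogonal group are closed.

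Later counting results concern polynomial rings of odd characteristic. Baier and Bhandari [BB] treat certain diagonal forms in five variables, and Han and Soffer Aranov [HS] obtain asymptotics for almost every form. There are measure rigidity theorems in positive characteristic [EG, MS], but, as noted in [HS], Ratner's orbit closure theorem is not available.

### New results

Call $Q$ **special** if
$$Q=\lambda Q_0\quad(p\ne2),\qquad\qquad Q=\lambda(Q_0+L^2)\quad(p=2),$$
where $\lambda\in k^\times$, $Q_0$ is a $K$-form, and $L$ is a linear form over $k$, possibly zero.

In the following theorems, $Q$ is nondegenerate and isotropic over $k$, in $n\ge3$ variables.

**Theorem A.** *Let $p$ be arbitrary. If $Q$ is not special, its values at primitive vectors of $\mathcal O^n$ are dense in $k$. If $Q$ is special, $Q(\mathcal O^n)$ is nowhere dense.*

**Theorem B.** *Let $Q$ be irrational. Then $0<|Q(x)|<\varepsilon$ has a solution $x\in\mathcal O^n$ for every $\varepsilon>0$, unless $p=2$, $n=3$ and*
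$$Q=\lambda\big(\psi(\ell_1,\ell_2)+L^2\big).\tag{1.1}$$
*Here $\lambda\in k^\times$, $L$ is a linear form over $k$, $\ell_1,\ell_2$ are independent linear forms over $K$, and $\psi$ is a binary $K$-form such that $\psi(x,y)+z^2$ is anisotropic over $K$.*

*Every nondegenerate form (1.1) is bounded away from zero on $\mathcal O^3\setminus\{0\}$. Irrational isotropic forms of this type exist for every $K$ of characteristic 2 and every $\nu$.*

**Theorem C.** *If $p\ne2$ and $n=3$, every orbit of $\mathrm{SO}(Q)$ on $\mathrm{SL}_3(k)/\mathrm{SL}_3(\mathcal O)$ is closed or dense.*

**Example.** Take $\mathcal O=\mathbb F_2[T]$ and $\xi\in k\setminus K$ with $|\xi|\ge1$. The form
$$Q=x^2+xy+y^2+(T^2+T)\xi^2z^2$$
is irrational. It is isotropic because its last coefficient has even valuation, and so is a norm from the unramified quadratic extension of $k$.

For $(x,y)\ne(0,0)$, the polynomial $(T^2+T)(x^2+xy+y^2)$ vanishes to odd order at $T=0$. It therefore contains a monomial of odd degree, which adding a square cannot cancel. It follows that $|Q|\ge|T|^{-1}$ on $\mathcal O^3\setminus\{0\}$.

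### Method

We use the polynomial divergence method of Margulis and Ratner [Ma, R], the covering and linearization ideas of [DM2, KM], and the entropy argument of Margulis and Tomanov [MT], which was used in positive characteristic in [MS]. We prove the versions we need. We use neither the theorem of [Mo] nor a measure classification theorem.

## 2. Preliminaries

Let $\mathfrak o$ be the valuation ring of $k$, $\pi$ a uniformizer, and $|\cdot|$ the normalized absolute value. The ring $\mathcal O$ is discrete and cocompact in $k$, and $\mathcal O^\times$ is finite.

For $p=2$, a superscript $(2)$ denotes the subring of squares. For any nonsquare $\theta\in K$, the pair $1,\theta$ is a basis of $K$ over $K^{(2)}$ and of $k$ over $k^{(2)}$. Hence
$$\xi,\eta\in k,\quad \xi^2+\theta\eta^2\in K\quad\Longrightarrow\quad\xi,\eta\in K.\tag{2.1}$$
A fractional ideal has discrete image in the additive quotient $k/k^{(2)}$, since that image is a finitely generated $\mathcal O^{(2)}$-module of rank one. Put $(k',K')=(k^{(2)},K^{(2)})$ if $p=2$, and $(k',K')=(k,K)$ otherwise.

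### Lattices

A *lattice* is a finitely generated $\mathcal O$-submodule $\Lambda\subset k^3$ with $\Lambda\otimes_{\mathcal O}k=k^3$. It defines a $K$-structure $K\Lambda$, and hence notions of rational, special and primitive. We can write $\Lambda=\mathcal Oe\oplus\Lambda'$, and then all vectors of $e+\Lambda'$ are primitive.

Fix a lattice $\Lambda_0$, and put $G=\mathrm{SL}_3(k)$ and $X=G\Lambda_0$. Stabilizers of points of $X$ are discrete. Let $X_\varepsilon$ be the set of lattices in $X$ with no nonzero vector of maximum norm less than $\varepsilon$. It is open, and it is compact by Mahler's criterion.

Up to a scalar and a change of basis, every nondegenerate isotropic ternary form is
$$q=x_1x_3-x_2^2.$$
Sections 3–6 prove the following.

**Theorem 2.1.** *Suppose $q$ is not special with respect to $\Lambda_0$. Then its values at primitive vectors of $\Lambda_0$ are dense in $k$. If $p\ne2$, then $\mathrm{SO}(q)\Lambda_0$ is dense in $X$.*

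### Subgroups

Let $W^+$ and $W^-$ be the upper and lower unitriangular groups. Put
$$u_t=\begin{pmatrix}1&2t&t^2\\0&1&t\\0&0&1\end{pmatrix},\qquad u_t^-=\begin{pmatrix}1&0&0\\t&1&0\\t^2&2t&1\end{pmatrix},$$
$$v_m=1+mE_{13},\qquad v_m^-=1+mE_{31},\qquad d(s)=\mathrm{diag}(s,1,s^{-1}).$$
Write $U=\{u_t\}$, $U^-=\{u^-_t\}$, $v(M)=\{v_m:m\in M\}$, and similarly $v^-(M)$. Note that
$$q(v_mx)=q(x)+mx_3^2.$$

The group $H=\langle U,U^-\rangle\subset\mathrm{SO}(q)$ is the image of $\mathrm{SL}_2(k)$ acting on symmetric $2\times2$ matrices. It contains every $d(s^2)$ and is normalized by every $d(s)$. Fix
$$\tau=\pi^{-6},\qquad a=d(\tau)\in H.$$
Thus $\tau$ is both a square and a cube. Conjugation by $a$ multiplies the $(i,j)$ entry of a matrix by $\tau^{j-i}$.

We use two standard forms of the Mautner phenomenon for unitary representations. A vector fixed by $a$ is fixed by the group elements that $a^{\pm1}$ contracts. In a representation of $H$, a vector fixed by $U$ is fixed by $H$.

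**Lemma 2.2.**

1. *Every form near $q$ equals $\gamma\,q\circ g$, with $\gamma\in k$ and $g\in\mathrm{GL}_3(k)$ near $1$.*
2. *$\mathrm{SO}(q)=d(k^\times)H$. If $g\in G$ and $q\circ g=\gamma q$, then $\gamma^3=1$.*
3. *If $g_i\in G$ and $q\circ g_i\to q$, then $g_i=h_i\epsilon_i$ with $h_i\in\mathrm{SO}(q)$ and $\epsilon_i\to1$.*

*Proof.* The image of the differential of $(\gamma,g)\mapsto\gamma q\circ g$ at $(1,1)$ contains $q$ and every monomial divisible by $x_1$ or $x_3$. It is therefore surjective, which gives (1).

The group $H$ is doubly transitive on the conic $q=0$. A similitude preserving $ke_1$ and $ke_3$ preserves their orthogonal complement $ke_2$, so it equals some $\lambda d(s)$. Thus every similitude lies in some $\lambda d(k^\times)H$. It then has multiplier $\lambda^2$ and determinant $\lambda^3$. This gives (2).

For (3), use (1) to write $q\circ g_i=\gamma_iq\circ g_i'$ with $\gamma_i,g_i'\to1$. Then $g_i=\lambda_ih_ig_i'$ with $h_i\in\mathrm{SO}(q)$. Both $\lambda_i^2$ and $\lambda_i^3$ tend to $1$, so $\lambda_i\to1$. ∎

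### Three representations

Let $\mathcal W$ be the space of quadratic forms on $k^3$, taken modulo squares of linear forms when $p=2$. Write $[F]$ for the class of $F$. The group $G$ acts $k'$-linearly by $g[F]=[F\circ g^{-1}]$.

Let $\mathcal L(\Lambda)\subset\mathcal W$ be the image of the forms that are $\mathcal O$-valued on $\Lambda$. This is a discrete subgroup, and it spans a $K'$-structure on $\mathcal W$. For $p=2$ this is seen in a rational basis, where $\mathcal W=k^3\oplus(k/k^{(2)})^3$. If $[cq]\in\mathcal L(\Lambda)$ for some $c\ne0$, then $q$ is special with respect to $\Lambda$.

Each lattice thus gives three discrete groups, equivariantly:
$$\Lambda\subset k^3,\qquad\Lambda^*=\mathrm{Hom}(\Lambda,\mathcal O)\subset(k^3)^*,\qquad\mathcal L(\Lambda)\subset\mathcal W.$$

A vector has *weight $j$* if $a$ multiplies it by $\tau^j$. In each representation, the $U$-fixed subspace is the sum of its weight spaces. Direct substitution shows that it has no negative weights. Its weight zero part is
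$$\begin{cases}0\ \ (p\ne2),\quad ke_2\ \ (p=2)&\text{in }k^3,\\ 0&\text{in }(k^3)^*,\\ \{[cq]:c\in k\}&\text{in }\mathcal W.\end{cases}\tag{2.2}$$

## 3. Invariant measures that avoid special lattices

From here through Section 6, $q$ is not special with respect to $\Lambda_0$.

A *polynomial map* will mean a map of degree at most 4 over $k'$, from $k$ to a fixed finite-dimensional $k'$-space with an ultrametric norm. For a ball $D$, put $\|f\|_D=\max_D\|f\|$, and let $D'$ be the smallest ball properly containing $D$. There are a constant $C$ and a nondecreasing function $\omega$, with $\omega(\varepsilon)\to0$ as $\varepsilon\to0$, such that
$$\big|\{t\in D:\|f(t)\|<\varepsilon\|f\|_D\}\big|\le\omega(\varepsilon)|D|,\qquad\|f\|_{D'}\le C\|f\|_D.\tag{3.1}$$
Indeed, an affine substitution reduces to $D=\mathfrak o$. The nonzero polynomial maps form a compact set modulo scalars, and each has a null zero set.

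**Lemma 3.1.** *Let $(f_j)$ be a countable family of polynomial maps with $\|f_j\|_D\ge\rho$. Let $T\subset D$ be measurable. Suppose that for each $t\in T$, at most one $j$ has $\|f_j(t)\|<\rho$. Then, for $\varepsilon<\rho$,*
$$\big|\{t\in T:\|f_j(t)\|<\varepsilon\text{ for some }j\}\big|\le\omega(C\varepsilon/\rho)|D|.$$

*Proof.* For $t$ in this set, with its index $j$, let $D_t$ be the largest ball about $t$ on which $\|f_j\|<\rho$. It is a proper subball of $D$, and $\|f_j\|_{D_t}\ge\rho/C$. The maximal balls among the $D_t$ are disjoint. In each of them only one index contributes points of $T$, so (3.1) applies. ∎

Let $F_0$ be the group of $H$-fixed vectors of $\Lambda_0$. Thus $F_0=0$ for $p\ne2$, and $F_0=\Lambda_0\cap ke_2$ for $p=2$. Call $\Lambda\in X$ **regular** if

- the $U$-fixed vectors of $\Lambda$ are exactly $F_0$, and
- neither $\Lambda^*$ nor $\mathcal L(\Lambda)$ contains a nonzero $U$-fixed vector.

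The regular lattices form a Borel set invariant under $\langle a\rangle Uv(k)$.

**Lemma 3.2.** *The orbit $H\Lambda_0$ contains a regular lattice.*

*Proof.* Two distinct conjugates of $U$ in $H$ generate $H$. So if $w$ is not $H$-fixed, then $u_s^-w$ is $U$-fixed for at most one $s$. By (2.2) and our hypothesis, this applies to every $w$ in $\Lambda_0\setminus F_0$, $\Lambda_0^*\setminus0$ and $\mathcal L(\Lambda_0)\setminus0$. Hence $u_s^-\Lambda_0$ is regular for all but countably many $s$. ∎

**Proposition 3.3.** *Let $\Lambda$ be regular, and let $M\subset k$ be a closed additive subgroup with $\tau^2M=M$. Put $P_M=\langle a\rangle Uv(M)$. Then $\overline{P_M\Lambda}$ carries a $P_M$-invariant, $a$-ergodic probability measure for which almost every lattice is regular.*

*If $p\ne2$, then $\overline{\langle a\rangle W^+\Lambda}$ carries an $\langle a\rangle W^+$-invariant probability measure.*

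*Proof.* **Step 1: uniform estimates.** Let $\mu_0$ be a weak-\* limit of $|D|^{-1}\int_D\delta_{u_t\Lambda}\,dt$ as the balls $D$ increase to $k$. We claim that for small $\varepsilon$, with constants independent of the regular lattice $\Lambda$,
$$\mu_0(b^{-1}X_\varepsilon)\ge1-2\omega(C_1\varepsilon),\tag{3.2}$$
$$\mu_0\{z\in X_\eta:\operatorname{dist}([cq],\mathcal L(z))<\varepsilon\}\le\omega(C_{c,\eta}\varepsilon)\qquad(c\ne0,\ \eta>0).\tag{3.3}$$
Here (3.2) holds for $b=1$. If $F_0=0$, it holds for all $b\in G$ with the same $C_1$.

To prove (3.2), choose $c_0\in k^\times$ such that, for every $z\in X$, the operation $(x,y)\mapsto c_0\,x\times y$ maps $z\times z$ into $z^*$ and $z^*\times z^*$ into $z$. Let $\ell$ and $\ell^*$ be the shortest nonzero lengths in $z$ and $z^*$. Suppose $\ell\le\ell^*$. If $x\in z$ is shortest and $y\in z$ is independent of $x$, then
$$\ell\le\ell^*\le|c_0|\,\ell\,\|y\|.$$
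So all vectors of $z$ shorter than $|c_0|^{-1}$ lie on one line. The dual statement holds if $\ell^*\le\ell$.

Take $\rho\le|c_0|^{-1}$ smaller than the length of every nonzero vector of $F_0$. Consider the maps $t\mapsto bu_tx$, where one shortest nonzero $x\in\Lambda$ is chosen on each rational line. Only finitely many have norm less than $\rho$ at $t=0$, and these are nonconstant by regularity. For large $D$, Lemma 3.1 therefore applies on the set of times at which $bu_t\Lambda$ has $\ell\le\ell^*$. Apply it to the dual family at the remaining times. This proves (3.2).

To prove (3.3), apply Lemma 3.1 to the maps $t\mapsto u_tw-[cq]$, for $w\in\mathcal L(\Lambda)$, with $T=\{t\in D:u_t\Lambda\in X_\eta\}$. Take $\rho$ smaller than $\|[cq]\|$ and smaller than every nonzero length in $\mathcal L(z)$ for $z\in X_\eta$. Only $w=0$ gives a constant map. The set in (3.3) is open, so the bound passes to the limit.

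**Step 2: an invariant measure.** Every $P_M$-translate of $\mu_0$ is a limit of the same kind for a regular lattice. Hence (3.2) and (3.3) hold throughout the closed convex hull of $P_M\mu_0$. This hull is a compact set of probability measures. The solvable group $P_M$ has a fixed point $\mu$ in it.

The same argument for $\langle a\rangle W^+$, using only (3.2) for all $b$, proves the last assertion of the proposition.

**Step 3: regularity.** For $\mu$-almost every $z$, Poincaré recurrence gives $a^{-n_i}z=g_iz$ with $n_i\to\infty$ and $g_i\to1$. Let $w\ne0$ be a $U$-fixed vector in $z$, $z^*$ or $\mathcal L(z)$, and let $w_0$ be its weight zero part. The nonzero vectors $g_i^{-1}a^{-n_i}w$ lie in the same discrete group and converge to $w_0$. So $w_0$ is a nonzero element of that group. Applying this to $w-w_0$ shows that $w=w_0$.

By (2.2), it remains to control vectors in $ke_2$, when $p=2$, and vectors $[cq]$.

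Let $p=2$. If $F_0=0$, use (3.2) with $b=\mathrm{diag}(s^{-1},s^2,s^{-1})$, and let $s\to0$ and then $\varepsilon\to0$. This shows that $z\cap ke_2=0$ almost surely. If $F_0\ne0$, the condition $z\cap ke_2=F_0$ is closed. Indeed, if $g_iz$ satisfies it and $g_i\to1$, discreteness of $z$ forces $g_ie_2=e_2$ for large $i$. In both cases $z\cap ke_2=F_0$ almost surely.

For each fixed $c\ne0$, (3.3) shows that $[cq]\notin\mathcal L(z)$ almost surely. Only countably many $c$ need be considered. To see this, let $\delta$ be the determinant of a rational basis for $\Lambda_0$, and suppose $[cq]\in\mathcal L(z)$.

- If $p\ne2$, taking discriminants gives $c^3\delta^2\in K$.
- If $p=2$, the polar form $c\det(e_2,\cdot,\cdot)$ of $cq$ is rational for $z$. So its radical $ke_2$ is rational. Outside a null set this forces $F_0=z\cap ke_2\neq0$. Fixing $0\ne se_2\in F_0$, we get $c\in Ks/\delta$.

Thus almost every lattice is regular. A typical $P_M$-ergodic component of $\mu$ has the same property, and it is $a$-ergodic by Mautner. ∎

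## 4. Two ergodic lemmas

**Lemma 4.1 (returns).** *Let $J\subset Uv(k)$ be a closed subgroup normalized by $a$. Let $\mu$ be an $\langle a\rangle J$-invariant probability measure on $X$. For almost every $z$ the following hold.*

1. *The orbit $Jz$ visits each neighbourhood of $z$ with positive density.*
2. *For every $h\in J$, there are $h_n\to h$ in $J$ with $a^nh_na^{-n}z\to z$ as $n\to\infty$.*
3. *For every $h\in J$ and $j\in\{1,2\}$, there are $h_n\to h$ in $J$ with $a^nh_na^{jn}z\to z$ along a subsequence.*

*Proof.* Let $E_n$ be averaging over the compact group $J(n)=J\cap a^nW^+(\mathfrak o)a^{-n}$. Let $f$ be the indicator of an open set $O$. By reverse martingale convergence, $E_nf$ converges almost everywhere to a $J$-invariant function $\bar f$. This function is positive almost everywhere on $O$. Letting $O$ run through a countable base gives (1).

Fix a coset $D$ of $J(-i)$ in $J(i)$. Then $a^nDa^{-n}$ is a coset of $J(n-i)$ in $J(n+i)$. The index $I$ of these groups does not depend on $n$. Put $\phi_r=\sup_{n\ge r}|E_nf-\bar f|$. For $n-i\ge r$, the average of $f$ over $a^nDa^{-n}z$ differs from $\bar f(z)$ by at most $I\,E_{n+i}\phi_r(z)$. This bound tends to zero almost everywhere on letting $n\to\infty$ and then $r\to\infty$.

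Hence almost every $z\in O$ lies in one of the sets
$$O_{D,r}=\{y:\ a^nDa^{-n}y\cap O\ne\emptyset\text{ for all }n\ge r\}.$$
By Poincaré recurrence, almost every $z\in O_{D,r}$ also has $a^{(j+1)n}z\in O_{D,r}$ for infinitely many $n$. Letting $O$ and $D$ run through countable bases gives (2) and (3). ∎

Put $W_j^\pm=a^{\mp j}W^\pm(\mathfrak o)a^{\pm j}$. For a closed subgroup $J^\pm\subset W^\pm$ normalized by $a$, put
$$J_j^\pm=J^\pm\cap W_j^\pm,\qquad\kappa(J^\pm)=[J_0^\pm:J_1^\pm].$$
The next lemma is a version of the entropy argument of [MT].

**Lemma 4.2 (entropy).** *Let $\mu$ be an $\langle a\rangle J^+$-invariant probability measure on $X$, with support $Z$. Suppose that for almost every $z$,*
$$\{w\in W^-:wz\in Z\}\subset J^-.$$
*Then $\kappa(J^+)\le\kappa(J^-)$. If equality holds, $\mu$ is $J^-$-invariant.*

*Proof.* For $i,l\ge0$ with $i+l\ge n\ge1$, let $\Omega(i,l,n)$ be the compact open subgroup of $G$ defined by
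$$|g_{rs}|\le|\tau|^{-i(s-r)}\ \ (r<s),\qquad|g_{rs}|\le|\tau|^{-l(r-s)}\ \ (r>s),\qquad|g_{rr}-1|\le|\tau|^{-n}.$$
Fix $j\ge1$. For $n\ge2j$, put
$$\Omega_n^+=\Omega(0,n,n),\quad\Theta_n^+=\Omega(j,n,n),\quad\Omega_n^-=\Omega(n,0,n),\quad\Theta_n^-=\Omega(n,j,n).$$
As $n\to\infty$, the groups $\Omega_n^\pm$ decrease to $W_0^\pm$, and the groups $\Theta_n^\pm$ decrease to $W_j^\pm$. Reduction modulo $\tau^{-n}$ shows that $\Omega_n^-=\Theta_n^-W_0^-$.

For $z\in Z$, define
$$I_n^\pm(z)=\log\frac{\mu(\Omega_n^\pm z)}{\mu(\Theta_n^\pm z)}.$$
These functions are nonnegative. Their integrals are conditional entropies, bounded by $\log[\Omega_n^\pm:\Theta_n^\pm]$.

We have $\Omega_n^-=a^{-n}\Omega_n^+a^n$ and $\Theta_n^-=a^{j-n}\Theta_n^+a^{n-j}$. Since $\mu$ is $a$-invariant, it follows that $I_n^--I_n^+=\varphi\circ a-\varphi$ for some finite measurable $\varphi$. An integrable coboundary has integral zero, because its ergodic averages converge in $L^1$ and tend to zero in measure. Therefore
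$$\int I_n^+\,d\mu=\int I_n^-\,d\mu.\tag{4.1}$$

By recurrence under $a^{\pm1}$, almost every $z$ has trivial stabilizer in $W^\pm$. Its stabilizer in $\Omega_n^\pm$ is finite and decreases with $n$, so it is trivial for large $n$. For such $n$, the sets $h\Theta_n^+z$, with $h\in J_0^+/J_j^+$, are disjoint subsets of $\Omega_n^+z$ of equal measure. Fatou's lemma gives
$$\liminf_n\int I_n^+\,d\mu\ge j\log\kappa(J^+).\tag{4.2}$$

Let $\mathrm{Ent}_n(z)$ be the entropy of the partition of $\Omega_n^-z$ into $\Theta_n^-$-orbits, for the normalized restriction of $\mu$. Then $\int I_n^-\,d\mu=\int\mathrm{Ent}_n\,d\mu$, and $\mathrm{Ent}_n\le\log[W_0^-:W_j^-]$.

Let $z$ be typical. If a coset $W_j^-w\subset W_0^-$ misses $J^-$, then $W_j^-wz$ misses $Z$. By compactness, so does $\Theta_n^-wz$ for large $n$. Thus, for large $n$, all the mass of $\Omega_n^-z$ lies on the $\kappa(J^-)^j$ distinct orbits
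$$\Theta_n^-hz,\qquad h\in J_j^-\backslash J_0^-.\tag{4.3}$$
So $\limsup_n\mathrm{Ent}_n(z)\le j\log\kappa(J^-)$. Together with (4.1) and (4.2), this proves the inequality.

If equality holds, then $\mathrm{Ent}_n\to j\log\kappa(J^-)$ in measure. Hence the conditional distribution on the orbits (4.3) tends in measure to the uniform distribution.

Let $f$ be locally constant with compact support. Choose $j$ so large that $f$ is invariant under every $\Theta_n^-$. Conditioning on the $\Omega_n^-$-orbits and letting $n\to\infty$ gives
$$\int f\,d\mu=\int\!\!\int_{J_0^-}f(hz)\,dh\,d\mu(z),$$
where $dh$ is the Haar probability measure. So $\mu$ is $J_0^-$-invariant. Conjugating by powers of $a$ shows that it is $J^-$-invariant. ∎

## 5. Extra invariance

Put $Y=\overline{H\Lambda_0}$. A closed subgroup $M\subset k$ with $\tau^2M=M$ is a vector space over $\mathbb F_p((\tau^{-2}))$, and $k$ has finite dimension over this field. If such an $M$ has an interior point, then $M=k$.

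Consider pairs $(\mu,M)$ in which $\mu$ is a $P_M$-invariant, $a$-ergodic probability measure on $Y$ giving full mass to regular lattices. Such a pair exists with $M=0$, by Lemma 3.2 and Proposition 3.3. **Fix a pair with $M$ of maximal dimension**, and put $Z=\operatorname{supp}\mu$. Then
$$M=\{m\in k:v_mZ=Z\}.\tag{5.1}$$
Indeed, Proposition 3.3 applies to the group on the right and a regular point of $Z$, so maximality gives equality.

For almost every $z$, the orbit $\langle a\rangle z$ is dense in $Z$. For such $z$ we have the following principle.

> **(T)** If a set $\mathcal S\subset W^+$ satisfies $a\mathcal Sa^{-1}=\mathcal S$ and $\mathcal Sz\subset Z$, then every element of $\mathcal S$ preserves $Z$.

To see this, note that $\mathcal Sa^nz\subset Z$ for all $n$, so $\mathcal SZ\subset Z$. Elements of $W^+$ have finite order, so each inclusion $gZ\subset Z$ is an equality.

**Lemma 5.1.** *For almost every $z$, the following holds. Suppose that $wz\in Z$, where*
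$$w=1+b_1E_{21}+b_2E_{32}+cE_{31}.$$
*Put $\beta=2b_1-b_2$ and $\beta'=2b_1+b_2$. Then, for all $t\in k$ and $m\in M$:*

1. *$\beta t^3\in M$ and $\beta'tm\in M$.*
2. *$Z$ is invariant under $1+(b_2-4b_1)t^2E_{12}+(b_1-b_2)t^2E_{23}+(c+\beta b_2)t^4E_{13}$.*
3. *If $M=k$, then $Z$ is invariant under $1+b_2mE_{12}-b_1mE_{23}-cm^2E_{13}$.*

*Proof.* We use Lemma 4.1(3) with $J=Uv(M)$. For $h=u_tv_m$, put
$$A(h)=h(b_1E_{21}+b_2E_{32})h^{-1},\qquad A'(h)=c\,hE_{31}h^{-1}.$$
Multiplication gives $A(h)_{13}=\beta t^3-\beta'tm$. Put $\epsilon=\tau^{-n}$. The conjugate $g_n$ of $w$ by $a^nh_na^{jn}$ has entries
$$(g_n)_{rs}=\delta_{rs}+\epsilon^{j+r-s}A(h_n)_{rs}+\epsilon^{2j+r-s}A'(h_n)_{rs}.\tag{5.2}$$
It satisfies $g_n\,a^nh_na^{jn}z=a^nh_na^{jn}wz\in Z$.

Take $j=2$. Then $g_n\to v_{A(h)_{13}}$, so $v_{\beta t^3-\beta'tm}z\in Z$. Put $m=0$. Since $\tau$ is a cube, (T) and (5.1) give $\beta t^3\in M$. It follows that $v_{\beta'tm}z\in Z$ for all $t$. A second application of (T) completes (1).

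Now take $j=1$. By (1), and because $\tau$ is a cube, $m_n=\epsilon^{-1}A(h_n)_{13}$ lies in $M$. So $v_{-m_n}$ preserves $Z$. By (5.2), with $A=A(h)$ and $A'=A'(h)$,
$$v_{-m_n}g_n\longrightarrow1+A_{12}E_{12}+A_{23}E_{23}+(A'_{13}-A_{13}A_{33})E_{13}.$$
This limit therefore maps $z$ into $Z$. For $h=u_t$ we have
$$A_{12}=(b_2-4b_1)t^2,\quad A_{23}=(b_1-b_2)t^2,\quad A_{33}=-b_2t,\quad A'_{13}=ct^4.$$
For $h=v_m$ we have
$$A_{12}=b_2m,\quad A_{23}=-b_1m,\quad A_{13}=0,\quad A'_{13}=-cm^2.$$
These give the matrices in (2) and (3). The first family is normalized by $a$ because $\tau$ is a square. The second is normalized by $a$ when $M=k$. Apply (T). ∎

**Proposition 5.2.** *If $M\ne k$, then $\mu$ is $H$-invariant. If also $p\ne2$, then $M=0$.*

*Proof.* Let $z$ and $w$ be as in Lemma 5.1.

We first exclude the case $p=3$, $M\ne0$. In that case part (1) gives $\beta'=0$, so $b_1=b_2=\beta$. Part (2) gives $(c+b_1^2)t^4\in M$ for all $t$. Nonzero fourth powers form an open set, so $c=-b_1^2$. Thus $w$ lies in
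$$J^-=\{1+b(E_{21}+E_{32})-b^2E_{31}:b\in k\},$$
which is a group in characteristic 3. But $\kappa(J^-)=|\tau|<\kappa(Uv(M))$. This contradicts Lemma 4.2.

So $p\ne3$ or $M=0$. In either case part (1) gives $\beta=0$, since nonzero cubes form an open set when $p\ne3$. Then
$$w=u^-_{b_1}v^-_{c-b_1^2},$$
and the matrix in part (2) is $u_{-b_1t^2}v_{(c-b_1^2)t^4}$. Hence $c-b_1^2\in M$, that is, $w\in U^-v^-(M)$.

Interchanging $e_1$ and $e_3$ shows that $\kappa(U^-v^-(M))=\kappa(Uv(M))$. By Lemma 4.2, $\mu$ is $U^-$-invariant, and hence $H$-invariant.

Finally, $d(s^2)\in H$, so (5.1) gives $s^4M=M$ for all $s\ne0$. For $p\neq2$ this forces $M=0$. ∎

**Proposition 5.3.** *If $p\ne2$ and $M=k$, then $Z=X$.*

*Proof.* Suppose first that some $z,w$ as in Lemma 5.1 have $\beta'\ne0$. Then $(b_2,-b_1)$ and $(2,1)$ are independent. The matrices in part (3), together with $Uv(k)$, therefore generate $W^+$. By Proposition 3.3, $Z$ carries an $\langle a\rangle W^+$-invariant probability measure. Lemma 4.2, with $J^\pm=W^\pm$, makes that measure $G$-invariant. So $Z=X$.

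Otherwise, apply Lemma 4.2 with $J^+=Uv(k)$ and $J^-=\{w\in W^-:2b_1+b_2=0\}$. Both have $\kappa=|\tau|^3$. So the stabilizer $G_Z$ of $Z$ contains $U$, $v(k)$ and $v^-(k)$. In particular it contains the copy $G_{13}$ of $\mathrm{SL}_2(k)$ acting on coordinates 1 and 3.

The group $G_{13}$ moves $u_1e_2=(2,1,0)$ to $u_1e_3=(1,1,1)$. So some element of $G_Z$ sends $e_1$ to $e_2$. Conjugating $v(k)$ by it gives $\{1+s\,e_2\otimes\phi:s\in k\}\subset G_Z$, for a covector $\phi\neq0$ with $\phi(e_2)=0$. Conjugating further by $G_{13}$ gives all $1+sE_{21}$ and $1+sE_{23}$.

Dually, $G_{13}$ moves the covector $x_2\circ u_1$ to $x_1\circ u_{1/2}$. The same argument gives all $1+sE_{12}$ and $1+sE_{32}$. Hence $G_Z=G$. ∎

## 6. Proof of Theorem 2.1

Let $S$ be the closure of the set of values of $q$ at primitive vectors of $\Lambda_0$. By continuity, $S$ contains the values of $q$ at primitive vectors of every lattice in $Y$.

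Suppose $M=k$. Choose a primitive vector $x$ with $x_3\ne0$ in a lattice of $Z$. Then $S\supset q(x)+kx_3^2=k$. For $p\ne2$, Proposition 5.3 also gives $Y=X$. So the theorem holds in this case.

Assume from now on that $M\ne k$. We show that $M=0$ is impossible, and that $S=k$ when $p=2$ and $M\ne0$. By Proposition 5.2, this suffices.

The measure $\mu$ is $H$-invariant, so it is $U$-ergodic by Mautner. Fix a regular $z\in Z$ with the following properties: $Uz$ is dense in $Z$, $z$ is recurrent under both $a$ and $a^{-1}$, and $z$ satisfies Lemma 4.1 for $J=U$. Put $P=\langle a\rangle U$.

If $M=0$, put $N=0$. Otherwise $p=2$; fix $0\ne\alpha\in M$ and put $N=\alpha k^{(2)}$. Let $\mathcal N$ be the group of diagonal quadratic forms with coefficients in $N$. These forms take all their values in $N$.

### Step 1: transverse returns

**Lemma 6.1.** *There are $g_i\to1$ in $G$ with $g_iz\in Pz$ and $q\circ g_i\notin kq+\mathcal N$.*

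*Proof.* Suppose not. Then there is a compact open subgroup $\Omega$ such that every $g\in\Omega$ with $gz\in Pz$ satisfies
$$q\circ g\in c_gq+\mathcal N,\qquad|c_g-1|<1.$$
Let $\Delta$ be the group generated by the elements $\gamma=g^{-1}h$, where $g\in\Omega$, $h\in P$ and $gz=hz$. It stabilizes $z$. Its generators satisfy $q\circ\gamma^{-1}\in c_gq+\mathcal N$.

Consider $k^3$, its dual, $\mathcal W$, or the space of matrices under conjugation. In each of these:

> **($*$)** A vector $w$ with bounded $\Delta$-orbit is fixed by $P$.

Indeed, $hw=g\gamma w$ stays bounded over all $h\in P$ with $hz\in\Omega z$. So $u_tw$ is bounded on a set of positive density, and is constant by (3.1). Also $a^nw$ is bounded along sequences $n\to+\infty$ and $n\to-\infty$, so $w$ has weight zero.

We claim that $c_g=1$ for every generator. Since $|c_g-1|<1$, it suffices to show that $c_g$ is a root of unity. If $N=0$, this is Lemma 2.2(2).

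If $N\ne0$, then $p=2$, and the polar form of $q$ is $\det(e_2,\cdot,\cdot)$. Comparing polar forms gives $\gamma e_2=c_ge_2$. The group $\Delta$ is not abelian. Otherwise ($*$) would make its elements commute with $P$, so they would be scalars. Then $\Delta$ would be finite, contradicting ($*$) in $k^3$.

The fixed space of $[\Delta,\Delta]$ in $k^3$ is therefore a proper subspace. It contains $e_2$, is $\Delta$-invariant, and is rational for $z$. If it were a plane, $\Delta$ would act on its annihilator through the finite group $\mathcal O^\times$. Then ($*$) would give a nonzero $P$-fixed covector, contrary to (2.2). So $ke_2$ is rational for $z$, and $c_g\in\mathcal O^\times$. This proves the claim.

It follows that $\Delta$ fixes a nonzero vector of $\mathcal W$, namely $[q]$ if $N=0$, and $[\alpha^{-1}q]$ otherwise. Since $\Delta$ preserves $\mathcal L(z)$, its fixed space is defined over $K'$. So it contains a nonzero vector of $\mathcal L(z)$. By ($*$) this vector is $U$-fixed, contradicting the regularity of $z$. ∎

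### Step 2: a limiting form

Let $N'=k$ if $N=0$. Otherwise let $N'$ be a $k^{(2)}$-linear complement of $N$ in $k$. Modulo $\mathcal N$, the form $q\circ g_i$ equals $q_i=\gamma_iq+r_i$, where
$$r_i=\alpha_{4,i}x_1^2+\alpha_{3,i}x_1x_2+\alpha_{2,i}x_2^2+\alpha_{1,i}x_2x_3+\alpha_{0,i}x_3^2\ne0.$$
Here $\gamma_i\to1$, every $\alpha_{l,i}\to0$, and $\alpha_{l,i}\in N'$ for even $l$.

We claim that, after passing to a subsequence of $(g_i)$ or repeating one of its terms, there are $T_i\in k$ such that
$$u_{-T_i}z\to z,\qquad q_i\circ u_{T_i}\to\gamma q+mx_3^2,\qquad m\notin N,\quad|\gamma-1|<1.\tag{6.1}$$

If some $r_i$ with $|\gamma_i-1|<1$ is a multiple of $x_3^2$, repeat that term and take $T_i=0$.

Otherwise, for large $i$, let $n_i$ be the largest integer such that
$$\max_{1\le l\le4}|\alpha_{l,i}\tau^{ln_i}|\le1.$$
Then $n_i\to\infty$. Along a subsequence, $\sum_l\alpha_{l,i}\tau^{ln_i}t^l$ converges to a nonzero polynomial $f(t)=\sum_{l=1}^4f_lt^l$, with $f_2,f_4\in N'$.

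Some value $m=f(t)$ lies outside $N$. If $f'\ne0$, this holds because the image of $f$ has an interior point. If $N=0$, it holds because $f\ne0$. In the remaining case $p=2$, and $f=f_2t^2+f_4t^4$ takes values in $N'$.

By Lemma 4.1(2), choose $t_i\to t$ so that $T_i=\tau^{n_i}t_i$ satisfies $u_{-T_i}z\to z$. The coefficient of $x_3^2$ in $r_i\circ u_{T_i}$ is $\sum_l\alpha_{l,i}T_i^l$, which tends to $m$. Every other coefficient is an integer combination of terms $\alpha_{l,i}T_i^{l'}$ with $l'<l$, and so tends to zero. This proves (6.1), with $\gamma=1$ in this case.

### Step 3: $M=0$ is impossible

Suppose $M=0$. Then $N=0$ and $q_i=q\circ g_i$. In the case of a repeated term, $q\circ g_i=\gamma q\circ v_{m/\gamma}$, so Lemma 2.2(2) gives $\gamma=1$ there too.

By (6.1) and Lemma 2.2(3), we have $g_iu_{T_i}=h_i\epsilon_iv_m$, with $h_i\in\mathrm{SO}(q)$ and $\epsilon_i\to1$. Hence
$$\epsilon_iv_mu_{-T_i}z=h_i^{-1}g_iz\ \in\ \mathrm{SO}(q)Z=\bigcup_{|\pi|\le|s|\le1}d(s)Z.$$
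The last set is closed, so $v_mz\in d(s)Z$ for some $s$.

Both $Z$ and $d(s)Z$ are $H$-invariant. Since $Uz$ is dense in $Z$ and $U$ commutes with $v_m$, we get $v_mZ\subset d(s)Z$. Apply $a^{-n}$ and let $n\to\infty$. This gives $Z\subset d(s)Z$, and hence $d(s)Z\subset d(s^2)Z=Z$.

So $v_m$ preserves $Z$. Since $m\ne0$, this contradicts (5.1).

### Step 4: $p=2$ and $M\ne0$

For $h\in H$ we have $(hx)_3=r^2x_1+s^2x_3$, where $(r,s)$ is the bottom row of the corresponding matrix in $\mathrm{SL}_2(k)$. If $q(x)$ is not a square, then neither is $x_1x_3$, so $x_1,x_3$ is a basis of $k$ over $k^{(2)}$. Therefore
$$q(x)\notin k^{(2)}\quad\Longrightarrow\quad\{(hx)_3:h\in H\}=k^\times.\tag{6.2}$$

Some primitive $x\in z$ has $q(x)\notin k^{(2)}$. Otherwise, write $z=\mathcal Oe\oplus\Lambda'$. The $k^{(2)}$-polynomial $q\bmod k^{(2)}$ would vanish on $e+\Lambda'$, and hence on $e+k\Lambda'$ by Zariski density. By scaling and continuity it would vanish on $k^3$, which is false.

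Let $\Sigma$ be the set of values of $q$ at primitive vectors of $z$. Since $g_iz\in Hz$, the values of $q_i\circ u_{T_i}$ at primitive vectors of $u_{-T_i}z$ lie in $\Sigma+N$. By (6.1),
$$\gamma q(x)+mx_3^2\in\overline{\Sigma+N}$$
for every primitive $x\in z$. The form on the left is $U$-invariant, and $Uz$ is dense in $Z$. So the same holds for the primitive vectors of every lattice in $Z$.

Apply this to the vectors $hx$, where $h\in H$ and $x\in z$ is primitive with $q(x)\notin k^{(2)}$. By (6.2), and because $m\notin N$,
$$\overline{\Sigma+N}\supset\gamma q(x)+mk^{(2)}+N=k.\tag{6.3}$$

Finally, $Z$ is invariant under $v_\alpha$ and $H$. For a primitive vector $x$ of any lattice in $Z$, we therefore have
$$q(x)+\alpha(hx)_3^2=q(v_\alpha hx)\in S.$$
By (6.2), $q(x)+N\subset S$ whenever $q(x)$ is not a square.

The same conclusion holds if $q(x)$ is a square, $\alpha$ is not a square, and $x\notin ke_2$. In that case, first replace $x$ by $v_\alpha hx$ with $(hx)_3\ne0$. The new value is a nonsquare in the same coset of $N$.

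So $S$ contains all but finitely many of the cosets of $N$ that make up $\Sigma+N$. The possible exceptions are $k^{(2)}$, when $\alpha$ is a square, and the cosets coming from the finitely many primitive vectors in $z\cap ke_2$. Each coset of $N$ is closed and nowhere dense. Hence (6.3) gives $S=k$. This proves Theorem 2.1. ∎

## 7. Proofs of Theorems C and A

**Proof of Theorem C.** After a change of basis, the orbit is $\mathrm{SO}(q)\Lambda_0$. If $q$ is not special for $\Lambda_0$, the orbit is dense by Theorem 2.1.

Otherwise $cq\in\mathcal L(\Lambda_0)$ for some $c\ne0$. Suppose $h_i\Lambda_0=g_i\Lambda$, with $h_i\in\mathrm{SO}(q)$ and $g_i\to1$. The forms $cq\circ g_i$ lie in the discrete group $\mathcal L(\Lambda)$ and converge to $cq$. So $g_i\in\mathrm{SO}(q)$ for large $i$, and the orbit is closed. ∎

**Proof of Theorem A.** If $Q$ is special, its values lie in $\lambda\mathfrak a$ for $p\ne2$, or in $\lambda(\mathfrak a+k^{(2)})$ for $p=2$, where $\mathfrak a$ is a fractional ideal. These sets are closed and nowhere dense.

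Let $Q$ be nonspecial. It suffices to find a rational three-dimensional subspace $E$ on which $Q$ is nondegenerate, isotropic and nonspecial. Theorem 2.1 then applies to $E\cap\mathcal O^n$, whose primitive vectors are primitive in $\mathcal O^n$.

The form $Q$ has a hyperbolic pair over $k$, and an anisotropic vector orthogonal to that pair. By Lemma 2.2(1), these three vectors have neighbourhoods with the following property. Every triple $(y_1,y_2,y_3)$ in their product spans a nondegenerate isotropic ternary subspace, and $B(y_1,y_2)\ne0$. Let $O_1,O_2,O_3$ be the sets of rational points of these neighbourhoods. Each $O_i$ spans $K^n$.

Suppose that $Q$ is special on the span of every triple in $O_1\times O_2\times O_3$. Then on each such span, $B$ is a scalar multiple of a rational bilinear form.

Scale $Q$ so that $B(y_1^0,y_2^0)=1$ for one pair in $O_1\times O_2$. Varying $y_3$ shows that $B(y_1^0,\cdot)$ is rational on $K^n$. Hence $B(y_1^0,y_2)\in K^\times$ for all $y_2\in O_2$. It follows that $B(y_2,y_3)\in K$ throughout $O_2\times O_3$. So $B$ is rational. For $p\neq2$, this makes $Q$ special, a contradiction.

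Let $p=2$. For each triple there is now $\lambda\in K^\times$ with
$$Q(y_1),Q(y_2),Q(y_3)\in K+\lambda k^{(2)}.$$
The map $\bar Q:K^n\to k/K$ induced by $Q$ is additive and satisfies $\bar Q(sy)=s^2\bar Q(y)$. It is nonzero because $Q$ is not a $K$-form. Fix $y_1\in O_1$ with $Q(y_1)\notin K$.

By (2.1), the condition $Q(y_1)\in K+\lambda k^{(2)}$ determines $\lambda\in K^\times$ up to squares. So one $\lambda$ works for all $y_3\in O_3$, and therefore $Q(K^n)\subset K+\lambda k^{(2)}$.

The off-diagonal coefficients of $Q$ thus lie in $K$, and its diagonal coefficients lie in $K+\lambda k^{(2)}$. So $Q$ is special, again a contradiction. ∎

## 8. Proof of Theorem B

### The forms (1.1) have no small values

We may take $\lambda=1$. Let $x\in\mathcal O^3$ have $(\ell_1(x),\ell_2(x))\ne(0,0)$. Then $\psi(\ell_1(x),\ell_2(x))$ is a nonsquare in a fixed fractional ideal. That ideal has discrete image in $k/k^{(2)}$. So the distance from $Q(x)$ to $k^{(2)}$ is bounded below by a positive constant.

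The line $\ell_1=\ell_2=0$ is the radical of $B$, so $Q$ does not vanish on it. Hence $|Q|$ is also bounded below on the nonzero integral points of that line.

### Existence

Take a quaternion division algebra over $K$ that splits at $\nu$, for example one ramified at exactly two other places. Its reduced norm on the elements of trace zero has the form $\psi(x,y)+z^2$. This form is nondegenerate, anisotropic over $K$, and isotropic over $k$.

For $\xi\in k\setminus K$, the form $\psi(x,y)+\xi^2z^2$ is nondegenerate, isotropic and of type (1.1). It is irrational by (2.1).

### All other irrational forms have small nonzero values

By Theorem A, we may assume that $p=2$ and $Q=Q_0+L^2$, where $L$ is not defined over $K$. The polar form $B$ of $Q$ is also that of $Q_0$. Put
$$\mathcal C=\{y\in K^n\setminus\operatorname{rad}B:\ Q_0(y)\in K^{(2)}\}.$$

**Suppose $\mathcal C$ is empty.** If $n\ge4$, restrict $Q_0$ to a rational four-dimensional subspace on which $B$ is nondegenerate. By the Tsen–Lang theorem [L], every quadratic form in five variables over $K$ has a nontrivial zero. Applying this to $Q_0(y)+w^2$ produces a point of $\mathcal C$. So $n=3$.

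Let $r\in K^3$ span the radical. If $Q_0(r)$ were not a square, then for any rational $y\notin Kr$ we could choose $s\in K$ making $Q_0(y+sr)=Q_0(y)+s^2Q_0(r)$ a square. So $Q_0(r)$ is a square. In a rational basis ending with $r$, the form $Q$ now has the shape (1.1). The form $\psi(x,y)+z^2$ is anisotropic over $K$ because $\mathcal C$ is empty.

**Suppose $\mathcal C$ is nonempty.** We prove
$$\overline{Q(\mathcal O^n)}\supset k^{(2)},\tag{8.1}$$
which finishes the proof.

For $y\in\mathcal C$ with $Q_0(y)=w^2$, define
$$\Phi(x,s)=B(x,y)\,x+(Q_0(x)+s^2)\,y.$$
Expansion gives
$$Q_0(\Phi(x,s))=\big(sB(x,y)+w(Q_0(x)+s^2)\big)^2,\qquad B(\Phi(x,s),y)=B(x,y)^2.$$
So $\Phi$ sends rational points with $B(x,y)\ne0$ into $\mathcal C$. The map $\Phi$ is dominant. Indeed, over an algebraic closure, any $x'$ with $B(x',y)\ne0$ is obtained from $x=x'/\sqrt{B(x',y)}$ and $s=\sqrt{Q_0(x)}$.

Thus $\mathcal C$ is Zariski dense, and its points with $Q_0\ne0$ span $K^n$. We may therefore choose $y\in\mathcal C$ with $w\ne0$ and $L(y)\notin K$. Put
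$$b=w+L(y)\notin K,\qquad R(x)=bQ_0(x)+B(x,y)L(x).$$
Then
$$Q(\Phi(x,0))=R(x)^2,\qquad R(x)=b\,Q\big(x+b^{-1}L(x)y\big).\tag{8.2}$$
The substitution in the second identity has determinant $1+L(y)/b=w/b\ne0$. So $R$ is nondegenerate and isotropic. Writing $B_R$ for its polar form, we have
$$B_R(x,y)=wB(x,y),\qquad R(y)=bw^2\notin K.\tag{8.3}$$
The first expression takes a value in $K^\times$ at some rational $x$. Hence $R$ is irrational.

Let $y^\perp=\{x\in K^n:B(x,y)=0\}$. There are two cases.

*Case 1: $Q_0$ takes a nonsquare value $\theta$ on $y^\perp$.* Then $R$ takes both values $b$ and $b\theta$ on $K^n$.

Suppose $R=\lambda(R_0+L_1^2)$ were special. By (8.3), $\lambda\in K^\times$. We would then have $b\in K+\lambda\xi^2$ and $b\theta\in K+\lambda\eta^2$ for some $\xi,\eta\in k$. This gives $\eta^2+\theta\xi^2\in K$. By (2.1), $\xi\in K$, so $b\in K$, a contradiction.

So $R$ is not special. Choose $0\ne e\in\mathcal O$ with $\Phi(e\mathcal O^n,0)\subset\mathcal O^n$. By Theorem A, $R(e\mathcal O^n)=e^2R(\mathcal O^n)$ is dense in $k$. Now (8.2) gives (8.1).

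*Case 2: $Q_0$ takes only square values on $y^\perp$.* For $x,x'\in y^\perp$, the element $sB(x,x')$ is then a square for every $s\in K$. So $B$ vanishes on the hyperplane $y^\perp$. Thus $B$ has rank 2, and $n=3$.

Let $r\in K^3$ span the radical. Since $r\in y^\perp$, we have $Q(r)=\rho^2$ for some $\rho\in k^\times$. Since $R$ is irrational, some $x\in K^3$ has $R(x)\notin K\rho$. By (8.2),
$$Q\big(s\Phi(x,0)+s'r\big)=\big(sR(x)+s'\rho\big)^2.$$
Let $s,s'$ range over a nonzero ideal for which the argument on the left is integral. The numbers $sR(x)+s'\rho$ then form an $\mathcal O$-submodule of $k$ of rank two. It has infinite image in the compact group $k/\mathcal O\rho$, and it contains a cocompact subgroup of $\mathcal O\rho$, so it is not discrete. A nondiscrete $\mathcal O$-submodule of $k$ is dense, because $\mathcal O$ is cocompact. This gives (8.1). ∎
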